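\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\Id}{\mathrm{Id}}

\title[Generic curved Kakeya sets in all dimensions]{Curved Kakeya sets for generic phases\\ have dimension at least $(3n+1)/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge3$ and every phase in an open dense set of H\"ormander phases in $\R^n$, we prove that the associated curved Kakeya sets have Hausdorff dimension at least $\frac{3n+1}{4}$. We obtain $\frac52$ in $\R^3$ and $\frac{10}3$ in $\R^4$. The previous bound for generic phases, due to Guo, Liu and Xi, was $\frac{n+1}2+d_n$ with $d_n<\frac12$; it required $n$ to be odd and gave $2+\frac17$ in $\R^3$. Our bound holds for every phase of finite contact order and does not depend on the order. The proof compares broad and narrow behavior across scales by means of an entropy inequality on the space of curves. It also applies to local Nikodym sets for generic Riemannian metrics.
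\end{abstract}

\maketitle

\section{Introduction}

\subsection{Curved Kakeya sets}

A H\"ormander phase determines a family of curves in $\R^n$, each labelled by a position and a direction. We study how small a set can be if it contains one curve for each direction. Throughout, $n\ge3$ and $d=n-1$. We write $\mathbf x=(x,t)\in\R^d\times\R$, and $B^m_r$ is the open ball of radius $r$ about the origin of $\R^m$. The setting is that of \cite{GLX}.

\begin{definition}[H\"ormander phase]
Fix $\varepsilon_0>0$. Let $\mathbf H$ be the set of smooth real functions $\phi(\mathbf x;y)$ on $B^d_{\varepsilon_0}\times B^1_{\varepsilon_0}\times B^d_{\varepsilon_0}$ which satisfy, at every point,
\begin{itemize}
\item[$(H_1)$] $\operatorname{rank}\nabla_{\mathbf x}\nabla_y\phi=d$;
\item[$(H_2)$] $\det\nabla_{y'}^2\langle\nabla_{\mathbf x}\phi(\mathbf x;y'),G_0(\mathbf x;y)\rangle|_{y'=y}\ne0$, where $G_0=\bigwedge_{j=1}^d\partial_{y_j}\nabla_{\mathbf x}\phi$.
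\end{itemize}
We give $\mathbf H$ the $C^\infty$ topology.
\end{definition}

\begin{definition}[Curved Kakeya set]
Let $\phi\in\mathbf H$ and $0<\varepsilon_\phi\le\varepsilon_0$. We call $K\subset\R^n$ a curved Kakeya set for $(\phi,\varepsilon_\phi)$ if every $y\in B^d_{\varepsilon_\phi}$ admits an $\omega\in B^d_{\varepsilon_\phi}$ with
\[
\{\mathbf x\in B^d_{\varepsilon_\phi}\times B^1_{\varepsilon_\phi}:\nabla_y\phi(\mathbf x;y)=\nabla_y\phi(\omega,0;y)\}\subset K.
\]
\end{definition}

\subsection{Dimension bounds for generic phases}

Curved Kakeya sets always have dimension at least $\lceil\frac{n+1}2\rceil$ \cite{Wis,BG}, and for special phases they can be compressed into submanifolds of exactly this dimension \cite{Bou,MS,BG}. For odd $n$, Guo, Liu and Xi \cite[Theorem 1.1]{GLX} proved the bound $\frac{n+1}2+d_n$ on an open dense subset of $\mathbf H$, where $0<d_n<\frac12$ and $d_3=\frac17$.

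We show that the generic gain is at least linear in $n$, and that it occurs in even dimensions too. Put
\[
s_n=n-\max_{k\in\{0,\dots,d\}}\frac{k(d-k)}d=
\begin{cases}
\dfrac{3n+1}4,& n\text{ odd},\\[8pt]
\dfrac{3n+1}4+\dfrac1{4(n-1)},& n\text{ even}.
\end{cases}
\]

\begin{theorem}\label{thm generic}
For every $n\ge3$ there is an open dense set $\mathbf T\subset\mathbf H$ with the following property. If $\phi\in\mathbf T$ and $\varepsilon_\phi$ is small enough, then every curved Kakeya set $K$ for $(\phi,\varepsilon_\phi)$ satisfies
\[
\dimH K\ge s_n\ge\frac{3n+1}4 .
\]
\end{theorem}

In low dimensions the comparison is as follows.
\[
\begin{array}{l|cccc}
n&3&4&5&6\\ \hline
\text{earlier bound for generic phases}&15/7&3&3+d_5&4\\
s_n&5/2&10/3&4&24/5
\end{array}
\]

The set $\mathbf T$ is explicit. Suppose that $\nabla_x\nabla_y\phi(0;0)$ is invertible, as it is for a phase in normal form. Let $X_0(t)$ solve $\nabla_y\phi(X_0(t),t;0)=\nabla_y\phi(0;0)$ with $X_0(0)=0$, and set
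\begin{equation}\label{eq D}
D(t)=\nabla_y^2\phi(X_0(t),t;0)-\nabla_y^2\phi(0;0).
\end{equation}
Call a pair $(P,Q)$ of real $d\times d$ matrices \emph{admissible} if $\ker P\cap\ker Q=\{0\}$.

\begin{definition}[Transversality order]
A phase $\phi\in\mathbf H$ has transversality order at most $l$ if $\nabla_x\nabla_y\phi(0;0)$ is invertible and, for every admissible pair, $\det(P+D(t)Q)$ vanishes to order at most $l$ at $t=0$. The set of phases for which this holds for some $l$ is denoted by $\mathbf T$.
\end{definition}

\begin{theorem}\label{thm finite}
The conclusion of Theorem \ref{thm generic} holds for every phase of finite transversality order. In particular, it holds for every phase of finite contact order at the origin in the sense of \cite{DGGZ,GLX}.
\end{theorem}

For contact order $l$, the gain over $\frac{n+1}2$ in \cite[Theorem 1.2]{GLX} tends to zero as $l\to\infty$. Theorem \ref{thm finite} removes this dependence on $l$. An application to Nikodym sets is given in Theorem \ref{thm manifold}.

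\subsection{History and discussion}

Bourgain \cite{Bou} discovered Kakeya compression and began the study of generic phases. Sogge \cite{Sog} proved that Nikodym sets in three-manifolds of chaotic curvature have Minkowski dimension at least $\frac73$. Dai, Gong, Guo and Zhang \cite{DGGZ} developed the contact order condition in $\R^3$, where their oscillatory integral estimates give $2+\frac1{13}$ generically. Chen, Gan, Guo, Hickman, Iliopoulou and Wright \cite{CGGHIW} obtained a qualitative gain for analytic translation-invariant phases under a non-compression condition. Nadjimzadah \cite{Nad1} reached about $2.348$ for a class of translation-invariant phases in $\R^3$, and $\frac52$ for certain three-parameter families of curves.

Several papers have appeared since \cite{GLX}. Guo, Guth, Nadjimzadah, Shen and Zhang \cite{GGNSZ} proved a bound $2+\kappa$, with $\kappa>0$ depending on the family, for semi-algebraic families in $\R^3$ that admit no compression into a surface. They also showed that the surfaces needed for Wolff's hairbrush argument \cite{Wol} exist only when the curves can be straightened. Our exponent $\frac52$ equals Wolff's, but the proof uses no such surfaces. Du \cite{Du} constructed a curved Kakeya set of dimension exactly $\frac52$. His phase is not in $\mathbf T$, so it does not show that Theorem \ref{thm finite} is sharp.

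Nadjimzadah \cite{Nad2} showed that the classical Kakeya conjecture in \emph{all} dimensions would imply full dimension for a dense set of families of curves. That conjecture is a theorem in $\R^3$ \cite{WZ}, and a proof in $\R^4$ has been announced \cite{OAI}, but the density argument in \cite{Nad2} needs arbitrarily large dimensions. To our knowledge, the bounds of \cite{GLX} for odd $n$ and of \cite{BG} for even $n$ were the best unconditional ones on an open dense subset of $\mathbf H$.

We do not claim that $s_n$ is sharp, and \cite{Nad2} suggests that it is not. We prove no maximal function or oscillatory integral estimates. Straight lines do not have finite transversality order, so our results say nothing about the classical Kakeya problem.

\subsection{The method}

Choose a random curve from the Kakeya set and a random point on it. The codimension of the set is controlled by the normalized entropy $F$ of the curve given the point. Suppose, for this sketch only, that at every angular scale the velocities of the curves through a point span an affine $k$-plane.

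The curves through a point then lie along a $k$-dimensional subspace of the $2d$-dimensional space of curves. Also, by the Loomis--Whitney inequality, a horizontal slice of the set has full entropy in $k$ directions. Lemma \ref{lem slope} supplies a single number $\theta$ that bounds the entropy per dimension from above on the first subspace, and from below in the remaining $d-k$ directions of the slice. Since the slice has entropy $d-F$, we get
\[
F\le k\theta,\qquad d-F\ge k+(d-k)\theta,
\]
and hence $F\le k(d-k)/d$. A stopping time and a summation by parts allow $k$ to vary with the scale.

Several ingredients have well-known sources. The broad--narrow dichotomy is due to Bourgain and Guth \cite{BG}. Iterating Loomis--Whitney over scales is Guth's proof \cite{Gut} of the multilinear Kakeya inequality \cite{BCT}. Our multiscale use of entropy follows Hochman and Shmerkin \cite{HS} and Hochman \cite{Hoc}. Lemma \ref{lem slope} adapts the submodularity argument behind Harder--Narasimhan filtrations (see \cite{BS}). It is related to Brascamp--Lieb inequalities \cite{BCCT,CC} and to subcritical projection theorems (see \cite{BHZ}). With $Q=\Id$, the determinant defining $\mathbf T$ is the one used to prove polynomial Wolff axioms in \cite{KR,GWZ,GLX}. The new point is to control the broad and narrow estimates by the same $\theta$. None of the cited Kakeya estimates is used in the proofs.

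\subsection{Structure of the paper}

Section \ref{sec reduction} reduces Theorem \ref{thm finite} to a discretized estimate. Section \ref{sec entropy} contains the entropy tools, and Section \ref{sec contact} discusses transversality and contact order. In Section \ref{sec block} we treat one block of scales, and in Section \ref{sec proof} we combine the blocks. Section \ref{sec generic} shows that $\mathbf T$ is open and dense. Section \ref{sec Nikodym} concerns Nikodym sets.

\subsection*{Notation}

A function vanishes to order at most $l$ at a point if one of its derivatives of order $0,\dots,l$ is nonzero there. We always take $\delta=2^{-N}$ with $N$ a large integer. For a vector $z$ and $a\ge0$, we let $[z]_a$ be the half-open dyadic cube of side $2^{-\lfloor aN\rfloor}\sim\delta^a$ containing $z$. For a linear subspace $W$, we write $z/W$ for the orthogonal projection of $z$ onto $W^\perp$.

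Constants in $O(\cdot)$, $\lesssim$ and $\sim$ depend only on $n$ and the family of curves. The symbol $o(1)$ denotes a quantity tending to $0$ as $\delta\to0$. Its rate may depend on all fixed parameters, but not on the sets or random variables under consideration.

\section{Reduction to a discretized estimate}\label{sec reduction}

The argument applies to families of curves $t\mapsto(\gamma(\xi,t),t)$ that need not come from a phase.

\begin{definition}[Transverse family]
A smooth $\R^d$-valued function $\gamma(\xi,t)$, defined near the origin of $\R^{2d}\times\R$, is a transverse family if
\begin{itemize}
\item[$(T_1)$] the map $\xi\mapsto(\gamma(\xi,0),\partial_t\gamma(\xi,0))$ has invertible derivative at $\xi=0$;
\item[$(T_2)$] there is an $l$ such that, for every $2d\times d$ matrix $M$ of rank $d$, the function $\det(\nabla_\xi\gamma(0,t)M)$ vanishes to order at most $l$ at $t=0$.
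\end{itemize}
\end{definition}

For such a family we fix a small closed ball $\Omega\subset\R^{2d}$ and a small closed interval $J$, both centered at the origin. They are chosen in Lemma \ref{lem times}.

\begin{theorem}\label{thm family}
Let $\gamma$ be a transverse family and $E\subset\R^n$. Let $\mathcal A$ be the set of $\xi\in\Omega$ for which $\{t\in J:(\gamma(\xi,t),t)\in E\}$ has positive outer measure. If $\Theta(\mathcal A)$ has positive outer measure for some Lipschitz map $\Theta:\Omega\to\R^d$, then $\dimH E\ge s_n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm finite} from Theorem \ref{thm family}]
Let $\phi\in\mathbf T$ and $\xi=(\omega,y)$. The implicit function theorem defines $\gamma$ by
\[
\nabla_y\phi(\gamma(\xi,t),t;y)=\nabla_y\phi(\omega,0;y),\qquad\gamma(\xi,0)=\omega .
\]
Let $\Lambda(t)=(\partial_{y_i}\partial_{x_j}\phi(X_0(t),t;0))_{i,j}$, which is invertible for small $t$. Differentiating in $\xi$ gives
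\[
\Lambda(t)\nabla_\xi\gamma(0,t)=\bigl(\Lambda(0),\,-D(t)\bigr).
\]
If $M=\binom{M_1}{M_2}$ has rank $d$, then $(\Lambda(0)M_1,-M_2)$ is admissible. This proves $(T_2)$.

At the origin we have $\nabla_\omega\gamma=\Id$, $\nabla_y\gamma=0$ and $\nabla_y\partial_t\gamma=-\Lambda(0)^{-1}D'(0)$. The vector $(X_0'(0),1)$ is a nonzero multiple of $G_0(0;0)$, so $D'(0)$ is invertible by $(H_2)$. This proves $(T_1)$.

Take $\varepsilon_\phi$ so small that $B^d_{\varepsilon_\phi}\times B^d_{\varepsilon_\phi}\subset\Omega$. For each $y\in B^d_{\varepsilon_\phi}$, the set $K$ contains $(\gamma((\omega,y),t),t)$ for some $\omega\in B^d_{\varepsilon_\phi}$ and all $t$ near $0$. Now apply Theorem \ref{thm family} with $\Theta(\omega,y)=y$. The statement on contact order follows from Proposition \ref{prop contact} below.
\end{proof}

\begin{prop}\label{prop discrete}
Let $\gamma$ be a transverse family and $C_0,\epsilon>0$. The following holds for all sufficiently small $\delta=2^{-N}$. Let $\Xi\subset\Omega$ satisfy $\#\Xi\ge N^{-3}\delta^{-d}$ and
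\begin{equation}\label{eq ball}
\#(\Xi\cap B)\le C_0(r/\delta)^d\quad\text{for every ball $B$ of radius }r\ge\delta .
\end{equation}
For each $\xi\in\Xi$ let $S_\xi\subset J\cap\delta\Z$ satisfy $\#S_\xi\ge N^{-3}\delta^{-1}$. Then
\[
\#\bigl\{([\gamma(\xi,t)]_1,t):\xi\in\Xi,\ t\in S_\xi\bigr\}\ge\delta^{-s_n+\epsilon}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm family} from Proposition \ref{prop discrete}]
For each $y\in\Theta(\mathcal A)$ choose $\xi(y)\in\mathcal A$ with $\Theta(\xi(y))=y$. By countable subadditivity there are $c_0>0$ and $\mathcal Y\subset\Theta(\mathcal A)$ of outer measure at least $c_0$ such that, for $y\in\mathcal Y$, the curve $\xi(y)$ lies in $E$ for a set of times of outer measure at least $c_0$.

Take $N_0$ large, with $\sum_{N\ge N_0}N^{-2}<c_0$. Cover $E$ by dyadic cubes of side at most $2^{-N_0}$, and let $E_N$ be the union of those of side $2^{-N}$. Each $y\in\mathcal Y$ has an $N\ge N_0$ for which
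\[
J_{y,N}=\{t\in J:(\gamma(\xi(y),t),t)\in E_N\}
\]
has measure at least $N^{-2}$. One value of $N$ serves a set of $y$ of outer measure at least $N^{-2}$.

Let $\delta=2^{-N}$, take a maximal $\delta$-separated subset of these $y$, and let $\Xi$ consist of the corresponding points $\xi(y)$. Then $\#\Xi\gtrsim N^{-2}\delta^{-d}$, and \eqref{eq ball} holds because $\Theta$ is Lipschitz. Let $S_{\xi(y)}$ be the set of points of $J\cap\delta\Z$ within $\delta$ of $J_{y,N}$, so that $\#S_{\xi(y)}\gtrsim N^{-2}\delta^{-1}$. The resulting points $(\gamma(\xi,t),t)$ lie within $O(\delta)$ of $E_N$. By Proposition \ref{prop discrete}, $E_N$ consists of $\gtrsim\delta^{-s_n+\epsilon}$ cubes. Hence $E$ has positive $(s_n-\epsilon)$-dimensional Hausdorff measure.
\end{proof}

\section{Entropy and subspaces}\label{sec entropy}

\subsection{Basic facts}

All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information, both \emph{divided by $\log(1/\delta)$}. We use freely the chain rule and the fact that conditioning decreases entropy.

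If $X$ has at most $C\delta^{-s}$ possible values once $Y$ is known, then $H(X\mid Y)\le s+o(1)$. When this holds with $s=0$ and $C=O(1)$, we say that $Y$ \emph{essentially determines} $X$. Such counting bounds are used to exchange variables, through the inequalities
\begin{equation}\label{eq exchange}
\begin{aligned}
H(X\mid Y)&\le H(X'\mid Y)+H(X\mid X',Y),\\
H(X\mid Y)&\le H(X\mid Y')+H(Y'\mid Y).
\end{aligned}
\end{equation}
The chain rule for mutual information gives
\begin{equation}\label{eq info}
I(X;Y\mid X',Z)\le I(X;Y\mid Z)\quad\text{if $X'$ is a function of $(X,Z)$ or of $(Y,Z)$}.
\end{equation}

\subsection{A common slope for fibers and quotients}

Let $L,W\subset\R^{2d}$ be $d$-dimensional subspaces. We say that $L$ is \emph{$\tau$-transverse} to $W$ if $\operatorname{dist}(w,L)\ge\tau|w|$ for all $w\in W$.

\begin{lemma}\label{lem slope}
Let $\zeta$ be a random vector in $\R^{2d}$ and let $r\ge0$. There are $d$-dimensional subspaces $W_1,W_2$ with the following property. Let $s\ge0$, and let $L$ be a $d$-dimensional subspace that is $\delta^s$-transverse to $W_1$ and to $W_2$. If $V\subset L\subset U$ are subspaces with $\dim V=k$ and $\dim U=d+k$, then
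\[
(d-k)\,H\bigl([\zeta]_r\bigm|[\zeta/V]_r\bigr)\le k\,H\bigl([\zeta/U]_r\bigr)+O(s+1/N).
\]
\end{lemma}

\begin{proof}
Put $\Phi(W)=H([\zeta/W]_r)$ and $\Phi_j=\inf\{\Phi(W):\dim W=j\}$ for $0\le j\le2d$. Take a supporting line, at abscissa $d$, to the lower convex hull of the points $(j,\Phi_j)$. This gives $\theta,\mu\in\R$ and integers $j_-\le d\le j_+$ such that $\Phi_j\ge\mu-\theta j$ for all $j$, with equality at $j_\pm$. Choose subspaces $W_\pm$ of dimension $j_\pm$ with $\Phi(W_\pm)\le\Phi_{j_\pm}+1/N$. Then every subspace $W$ satisfies
\begin{equation}\label{eq extremal}
\Phi(W)-\Phi(W_\pm)\ge\theta(j_\pm-\dim W)-1/N .
\end{equation}
Let $W_1\supset W_-$ and $W_2\subset W_+$ be any subspaces of dimension $d$.

Let $(S,S')$ be either $(V,W_-)$ or $(U,W_+)$. We claim that a point $z$ within $\rho$ of both $S$ and $S'$ is within $3\delta^{-s}\rho$ of $S\cap S'$. Let $v\in S$ and $w\in S'$ be within $\rho$ of $z$. In the first case $\delta^s|w|\le\operatorname{dist}(w,L)\le2\rho$, so $|z|\le3\delta^{-s}\rho$. In the second case write $v-w=\ell+w_2$ with $\ell\in L$ and $w_2\in W_2$. Then $\delta^s|w_2|\le2\rho$ and $w+w_2=v-\ell\in U\cap W_+$. This proves the claim.

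By the claim, $[\zeta/(S\cap S')]_r$ has $O(\delta^{-2ds})$ possible values once $[\zeta/S]_r$ and $[\zeta/S']_r$ are both known. Each of these two variables alone essentially determines $[\zeta/(S+S')]_r$. The inequality $H(X,Y,Z)+H(Z)\le H(X,Z)+H(Y,Z)$ therefore yields
\begin{equation}\label{eq submodular}
\Phi(S\cap S')+\Phi(S+S')\le\Phi(S)+\Phi(S')+O(s+1/N).
\end{equation}

Since $V\cap W_-=\{0\}$, inequalities \eqref{eq submodular} and \eqref{eq extremal} give
\[
\Phi(\{0\})-\Phi(V)\le\Phi(W_-)-\Phi(W_-+V)+O(s+1/N)\le k\theta+O(s+1/N).
\]
The left side equals $H([\zeta]_r\mid[\zeta/V]_r)+O(1/N)$. Since $U+W_+=\R^{2d}$, we have $\dim(U\cap W_+)=j_+-(d-k)$, and the same two inequalities give
\[
\Phi(U)\ge\Phi(U\cap W_+)-\Phi(W_+)-O(s+1/N)\ge(d-k)\theta-O(s+1/N).
\]
Eliminating $\theta$ proves the lemma.
\end{proof}

\section{Transversality and contact order in $\R^n$}\label{sec contact}

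The next lemma fixes $\Omega$ and $J$. It is the only way in which $(T_2)$ enters the proof of Proposition \ref{prop discrete}.

\begin{lemma}\label{lem times}
For a transverse family, $\Omega$, $J$ and $c_1>0$ can be chosen as follows.
\begin{enumerate}
\item On $\Omega\times J$, the matrix $\nabla_\xi(\gamma,\partial_t\gamma)$ is invertible with bounded inverse.
\item Let $\xi\in\Omega$, let $W\subset\R^{2d}$ be a $d$-dimensional subspace, and let $t_1,\dots,t_m\in J$ be $\sigma$-separated, where $0<\sigma\le1$. Then $\ker\nabla_\xi\gamma(\xi,t_i)$ is $c_1\sigma^l$-transverse to $W$ for all but at most $l$ indices $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $(T_1)$. For (2), let $M$ range over the compact set of $2d\times d$ matrices with orthonormal columns, and put $g(t)=\det(\nabla_\xi\gamma(\xi,t)M)$. By $(T_2)$ and compactness, there is $c_2>0$ with $\max_{j\le l}|g^{(j)}(0)|\ge2c_2$ for $\xi=0$ and all $M$. By uniform continuity we may shrink $\Omega$ and $J$ so that each $M$ has a $j\le l$ with $|g^{(j)}|\ge c_2$ on all of $\Omega\times J$.

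The divided difference of $g$ at $j+1$ of the points $t_i$ equals $g^{(j)}(t_*)/j!$ for some $t_*\in J$. In absolute value it is at most $(j+1)\sigma^{-j}$ times the maximum of $|g|$ at those points. Hence $|g(t_i)|\ge c_2\sigma^l/(l+1)!$ for all but at most $l$ indices.

Let the columns of $M$ span $W$. For each of the remaining indices and each $w\in W$,
\[
\sigma^l|w|\lesssim|\nabla_\xi\gamma(\xi,t_i)w|\lesssim\operatorname{dist}(w,\ker\nabla_\xi\gamma(\xi,t_i)).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem polynomial}
Let $(P,Q)$ be admissible. Then $\det(P+SQ)$ is a linear combination of $1$ and the minors of $S$, and it is nonzero for some symmetric matrix $S$.
\end{lemma}

\begin{proof}
The first statement is the Cauchy--Binet formula for the product $(\Id,S)\binom PQ$.

Let $r=\operatorname{rank}Q$. Both $P(\ker Q)$ and $(\operatorname{im}Q)^\perp$ have dimension $d-r$, so they have a common complement $R$. The orthogonal projection $S_0$ onto $R$ maps $\operatorname{im}Q$ bijectively onto $R$, because $R^\perp\cap\operatorname{im}Q=\{0\}$. Choose a basis $b_1,\dots,b_d$ of $\R^d$ whose last $d-r$ vectors span $\ker Q$. The coefficient of $s^r$ in $\det(P+sS_0Q)$ is a nonzero multiple of
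\[
\det(S_0Qb_1,\dots,S_0Qb_r,Pb_{r+1},\dots,Pb_d)\ne0.\qedhere
\]
\end{proof}

We recall the definition of contact order from \cite[Section 4]{GLX}. Let $D$ be the symmetric matrix \eqref{eq D}. Let $f$ run over $\det D$ and the distinct monomials $D_{i_1j_1}\cdots D_{i_kj_k}$ with $1\le k\le d-1$, distinct row indices and distinct column indices. The phase has \emph{contact order at most $l$} at the origin if the vectors $(f'(0),\dots,f^{(l)}(0))$ are linearly independent.

\begin{prop}\label{prop contact}
A phase of contact order at most $l$ at the origin has transversality order at most $l$.
\end{prop}

\begin{proof}
Let $(P,Q)$ be admissible. By Lemma \ref{lem polynomial}, $\det(P+D(t)Q)=\lambda_0+\sum_f\lambda_ff(t)$, with coefficients that are not all zero. If some $\lambda_f\ne0$, then a derivative of order between $1$ and $l$ is nonzero at $0$. Otherwise the function is a nonzero constant.
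\end{proof}

\section{A broad--narrow estimate on a block of scales}\label{sec block}

\subsection{Definitions and statement}

Fix $\Xi$ as in Proposition \ref{prop discrete}. A random pair $(\xi,t)\in\Xi\times(J\cap\delta\Z)$ is \emph{spread} if it takes each value with probability at most $N^7\delta^n$. We always have $H(\xi)\le d+o(1)$, by \eqref{eq ball}, and $H(t)\le1+o(1)$. A spread pair therefore satisfies
\begin{equation}\label{eq spread}
H(\xi,t)\ge n-o(1),\qquad H(t\mid\xi)\ge1-o(1),\qquad I(\xi;t)=o(1).
\end{equation}
We denote the position, the velocity and the discretized point by
\[
x=\gamma(\xi,t),\qquad u=\partial_t\gamma(\xi,t),\qquad p=([x]_1,t).
\]
For another random curve $\xi^j$, we define $x^j$ and $u^j$ in the same way, with the same $t$.

\begin{prop}\label{prop block}
Fix integers $m>d$ and $0\le k\le d$. Fix $0<\eta\le a<a'\le1$ such that $\Delta=a'-a$ is an integer multiple of $\eta$, and put $\nu=\eta/m^3$. Let $\xi^0=\xi,\xi^1,\dots,\xi^k$ and $t$ be random variables such that each pair $(\xi^j,t)$ is spread. Assume that the following hold almost surely.
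\begin{itemize}
\item[(B)] For $1\le j\le k$ we have $[\xi^j]_a=[\xi]_a$ and $[x^j]_1=[x]_1$, and $u^j$ is at distance at least $\delta^{a+\nu}$ from the affine span of $u^0,\dots,u^{j-1}$.
\item[(N)] For $b\in\{a,a+\eta,\dots,a'-\eta\}$, the velocity $u$ lies within $\delta^{b+\eta}$ of an affine $k$-plane $\Sigma_b\subset\R^d$ that is a function of $([\xi]_b,p)$.
\end{itemize}
Then the quantities $F=H([\xi]_{a'}\mid[\xi]_a,p)$ and $G=H([x]_{a'}\mid[\xi]_a,t)$ satisfy
\[
(d-k)F\le k(G-k\Delta)+O(1/m)+o(1).
\]
\end{prop}

For the rest of this section we assume these hypotheses. We subdivide the block into shorter steps by setting
\[
h=\eta/m^2=m\nu,\qquad\mathcal C=\{a,a+h,\dots,a'-h\}.
\]
There are at most $1/h$ steps. An error $O(\nu)+o(1)$ in each step thus sums to $O(1/m)+o(1)$.

Let $\bar\xi\in\Omega\cap[\xi]_a$ be a point depending only on the cube $[\xi]_a$, and put
\[
A=\nabla_\xi\gamma(\bar\xi,t),\qquad A'=\nabla_\xi\partial_t\gamma(\bar\xi,t),\qquad L=\ker A .
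\]
Since $a\ge h$, for $c\in\mathcal C$ and $\xi'\in\Omega\cap[\xi]_c$ we have
\begin{equation}\label{eq linear}
\begin{aligned}
\gamma(\xi',t)-\gamma(\xi,t)&=A(\xi'-\xi)+O(\delta^{c+h}),\\
\partial_t\gamma(\xi',t)-\partial_t\gamma(\xi,t)&=A'(\xi'-\xi)+O(\delta^{c+h}).
\end{aligned}
\end{equation}

\subsection{The broad estimate}

The vectors $\delta^{-a}(u^j-\partial_t\gamma(\bar\xi,t))$, $0\le j\le k$, are bounded. Round them to points $v^j\in\delta^h\Z^d$, and set
\[
Y=(v^0,\dots,v^k,[t]_h),\qquad\text{so that}\qquad H(Y)\le O(h)+o(1).
\]
By (B) and the inequality $h>k\nu$, the vectors $v^j-v^0$, $1\le j\le k$, span a parallelepiped of $k$-volume $\gtrsim\delta^{k\nu}$. Let $U_0\subset\R^d$ be their span and let $U=A^{-1}(U_0)$. Then $U\supset L$, $\dim U=d+k$, and $U$ is a function of $([\xi]_a,t,Y)$.

\begin{lemma}\label{lem broad}
We have
\[
\sum_{c\in\mathcal C}H\bigl([\xi/U]_{c+h}\bigm|[\xi]_c,t,Y\bigr)\le G-k\Delta+O(1/m)+o(1).
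\]
\end{lemma}

\begin{proof}
Rescale around the curve $\bar\xi$ by putting $z=\delta^{-a}(x-\gamma(\bar\xi,t))$ and $q=(z,t)$. The vector $q$ is bounded. Write
\[
q=\sum_{j=0}^k\alpha_j(v^j,1)+(w,0),\qquad w=(z-tv^0)/U_0\in U_0^\perp .
\]
The linear map $q\mapsto(\alpha_0,\dots,\alpha_k,w)$ depends only on $Y$. It has norm $O(\delta^{-k\nu})$ and a bounded inverse.

\emph{Step 1: one scale.} Fix $c\in\mathcal C$ and put
\[
\beta=c-a,\qquad r=\beta+h,\qquad\mathcal F=([q]_\beta,[\xi]_a,Y).
\]
Let $X=([w]_r,[\alpha_0]_r,\dots,[\alpha_k]_r)$, and let $X_j$ be this tuple with $[\alpha_j]_r$ omitted. Given $Y$ and $[q]_r$, the tuple $X$ has $\lesssim\delta^{-O(\nu)}$ possible values. Conversely, $(X,Y)$ essentially determines $[q]_r$. The chain rule gives
\[
H(X\mid\mathcal F)\ge H([w]_r\mid\mathcal F)+\sum_{j=0}^kH(X\mid\mathcal F,X_j),
\]
and so, by \eqref{eq exchange},
\begin{equation}\label{eq LW}
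H([q]_r\mid\mathcal F)\ge H([w]_r\mid\mathcal F)+\sum_{j=0}^kH([q]_r\mid\mathcal F,X_j)-O(\nu)-o(1).
\end{equation}

Fix the values of $\mathcal F$ and $\xi^j$. The function $\psi(\cdot)=\delta^{-a}(\gamma(\xi^j,\cdot)-\gamma(\bar\xi,\cdot))$ is then known and has bounded $C^2$ norm. By (B), $|z-\psi(t)|\lesssim\delta^{1-a}\le\delta^r$. Also $|\psi'(t)-v^j|\lesssim\delta^h$, and $t$ lies in a known interval of length $O(\delta^{\max(\beta,h)})$. By Taylor's formula, $q$ lies within $O(\delta^r)$ of a known line parallel to $(v^j,1)$. Only the coordinate $\alpha_j$ varies along this line, so $X_j$ has $\lesssim\delta^{-O(\nu)}$ possible values. Hence
\begin{equation}\label{eq along}
H([q]_r\mid\mathcal F,X_j)\ge H([q]_r\mid[q]_\beta,\xi^j,Y)-O(\nu)-o(1).
\end{equation}
Here we used that $\xi^j$ determines $[\xi]_a$.

Next, $([\xi]_c,t,Y)$ essentially determines $\mathcal F$. Once $([\xi]_c,t,Y)$ is known, \eqref{eq linear} shows that $\delta^aw$ equals $(A\xi)/U_0$ plus a known vector plus $O(\delta^{c+h})$. Since $A$ is bounded and has a bounded right inverse, $|(A\zeta)/U_0|\sim|\zeta/U|$ for all $\zeta\in\R^{2d}$. It follows that
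\begin{equation}\label{eq across}
H([w]_r\mid\mathcal F)\ge H([\xi/U]_{c+h}\mid[\xi]_c,t,Y)-o(1).
\end{equation}

\emph{Step 2: summation.} Let $\mathcal S$ be the sum in the statement. Insert \eqref{eq along} and \eqref{eq across} into \eqref{eq LW}, and sum over $c$. As $[q]_0$ has $O(1)$ values, the chain rule gives
\[
H([q]_\Delta\mid[\xi]_a,Y)\ge\mathcal S+\sum_{j=0}^kH([q]_\Delta\mid\xi^j,Y)-O(1/m)-o(1).
\]
Since $(\xi^j,t)$ is spread,
\[
H([q]_\Delta\mid\xi^j,Y)\ge H(t\mid\xi^j)-H(t\mid[t]_\Delta)-H(Y)\ge\Delta-O(h)-o(1).
\]
Therefore
\begin{equation}\label{eq qlower}
H([q]_\Delta\mid[\xi]_a)\ge\mathcal S+(k+1)\Delta-O(1/m)-o(1).
\end{equation}

\emph{Step 3: passage to a slice.} We have
\[
H([q]_\Delta\mid[\xi]_a)\le H([t]_\Delta)+H([z]_\Delta\mid[\xi]_a,t)+I([z]_\Delta;t\mid[\xi]_a,[t]_\Delta).
\]
The first term is at most $\Delta+o(1)$, and the second is $G+o(1)$. For fixed $\xi$, the vector $z$ is an $O(1)$-Lipschitz function of $t$, so $(\xi,[t]_\Delta)$ essentially determines $[z]_\Delta$. The third term is therefore at most $I(\xi;t\mid[\xi]_a,[t]_\Delta)+o(1)$. This is $o(1)$ by \eqref{eq info} and \eqref{eq spread}. Comparing with \eqref{eq qlower} proves the lemma.
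\end{proof}

\subsection{The narrow estimate}

Fix a $\delta^h$-net of cardinality $\lesssim\delta^{-O(h)}$ in the Grassmannian of $k$-dimensional subspaces of $\R^d$. For each $b$ in (N), let $\Pi_b$ be the element of the net nearest to the direction space of $\Sigma_b$, with ties broken by a fixed rule. For $c\in\mathcal C\cap[b,b+\eta)$ put
\[
V_c=\{\zeta\in\R^{2d}:A\zeta=0,\ A'\zeta\in\Pi_b\}.
\]
By Lemma \ref{lem times}(1), this is a $k$-dimensional subspace of $L$.

\begin{lemma}\label{lem narrow}
For $c\in\mathcal C$, the pair $([\xi]_c,p)$ essentially determines $[\xi/V_c]_{c+h}$.
\end{lemma}

\begin{proof}
The pair determines $A$, $A'$, $\Sigma_b$ and hence $V_c$. Consider two outcomes with the same value of the pair, with curves $\xi,\xi'$, positions $x,x'$ and velocities $u,u'$. Then $|x'-x|\lesssim\delta\le\delta^{c+h}$. The vector $u'-u$ has length $O(\delta^c)$ and lies within $2\delta^{b+\eta}\le2\delta^{c+h}$ of the direction space of $\Sigma_b$. It thus lies within $O(\delta^{c+h})$ of $\Pi_b$. By \eqref{eq linear} and Lemma \ref{lem times}(1), $\xi'-\xi$ lies within $O(\delta^{c+h})$ of $V_c$.
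\end{proof}

\subsection{Proof of Proposition \ref{prop block}}

The subspaces $V_c\subset L\subset U$ are random, so we must condition on them before using Lemma \ref{lem slope}. The subspaces $W_1,W_2$ in that lemma may then depend on $t$. We deal with this by conditioning on $m$ times at once.

Let $R=(Y,(\Pi_b)_b)$. There are at most $1/\eta$ values of $b$, so
\[
H(R)\le O(h/\eta)+o(1)=O(m^{-2})+o(1).
\]
The subspaces $V_c,L,U$ are functions of $([\xi]_a,t,R)$. Let $(t_1,R_1)=(t,R)$, and extend this to a sequence $(t_i,R_i)$, $1\le i\le m$, that is independent and identically distributed conditionally on $\xi$. Let $Z$ be the whole sequence, and let $V_{c,i}\subset L_i\subset U_i$ be the subspaces associated with $([\xi]_a,t_i,R_i)$. By conditional independence and \eqref{eq spread},
\begin{equation}\label{eq cost}
I(\xi;Z)\le m\,I(\xi;t,R)\le m\bigl(I(\xi;t)+H(R)\bigr)\le O(1/m)+o(1).
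\end{equation}
Define
\[
f_c=H\bigl([\xi]_{c+h}\bigm|[\xi/V_{c,i}]_{c+h},[\xi]_c,Z\bigr),\qquad
g_c=H\bigl([\xi/U_i]_{c+h}\bigm|[\xi]_c,Z\bigr).
\]
By symmetry these numbers do not depend on $i$. Since $Z$ contains $(t,Y)$, Lemma \ref{lem broad} gives
\begin{equation}\label{eq g}
\sum_{c\in\mathcal C}g_c\le G-k\Delta+O(1/m)+o(1).
\end{equation}

The pair $([\xi]_a,[x]_1)$ is a function of $(\xi,t)$, and $t$ is a function of $Z$. So \eqref{eq info} gives
\[
I([\xi]_{a'};Z\mid[\xi]_a,p)\le I(\xi;Z\mid t)\le I(\xi;Z).
\]
Using the chain rule, and then Lemma \ref{lem narrow} and \eqref{eq cost}, we obtain
\begin{equation}\label{eq f}
F\le I(\xi;Z)+\sum_{c\in\mathcal C}H([\xi]_{c+h}\mid[\xi]_c,p,Z)\le\sum_{c\in\mathcal C}f_c+O(1/m)+o(1).
\end{equation}

It remains to compare $f_c$ with $g_c$. Let $\rho$ be the probability that $|t_1-t_2|<\delta^\nu$. Conditioning on whether this event occurs, we find
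\[
1-o(1)\le H(t_2\mid\xi,t_1)\le H(t_2\mid t_1)\le\rho(1-\nu)+(1-\rho)+o(1).
\]
Thus $\rho=o(1)$, and $t_1,\dots,t_m$ are $\delta^\nu$-separated with probability $1-o(1)$.

Fix a value of $([\xi]_c,Z)$ for which the times are separated. This fixes $\bar\xi$ and all the subspaces $V_{c,i}\subset L_i\subset U_i$. Apply Lemma \ref{lem slope} to the conditional law of $\xi$, with $r=c+h$, to get $W_1$ and $W_2$. By Lemma \ref{lem times}(2), when $\delta$ is small, $L_i$ is $\delta^{(l+1)\nu}$-transverse to both for all but at most $2l$ indices $i$. For each such $i$, with entropies computed in the conditional law,
\[
(d-k)H\bigl([\xi]_{c+h}\bigm|[\xi/V_{c,i}]_{c+h}\bigr)\le kH\bigl([\xi/U_i]_{c+h}\bigr)+O(\nu)+o(1).
\]
For the exceptional indices, and also when the times are not separated, the left side is at most $O(h)+o(1)$ because $[\xi]_c$ is fixed. Averaging over $i$ and over $([\xi]_c,Z)$ gives
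\[
(d-k)f_c\le kg_c+O(\nu+h/m)+o(1)=kg_c+O(\nu)+o(1).
\]
Sum over $c$ and use \eqref{eq g} and \eqref{eq f}. This proves Proposition \ref{prop block}.\qed

\section{Proof of Proposition \ref{prop discrete} via a stopping time}\label{sec proof}

Choose $\xi$ uniformly from $\Xi$, and then $t$ uniformly from $S_\xi$. Each value of $(\xi,t)$ has probability at most $N^6\delta^n$. We must bound from below the number of values of $p=([x]_1,t)$.

\subsection{Selection of the blocks}

Fix a large integer $m>d$ and put
\[
\eta_k=m^{-1-3(d-k)}\quad(0\le k\le d),\qquad
\mathcal G=\eta_0\Z\cap[0,1],\qquad
\kappa=\frac1{2n\,\#\mathcal G}.
\]
For $b\in\mathcal G$, let $\mu_b$ be the conditional law of $u$ given $([\xi]_b,p)$. This is a random measure on $\R^d$. Call it \emph{$k$-narrow} if it gives mass at least $1-\kappa$ to the $\delta^{b+\eta_k}$-neighborhood of some affine $k$-plane. In that case fix such a plane $\Sigma_{b,k}$ as a function of $([\xi]_b,p)$. Note that $\mu_b$ is always $d$-narrow.

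Start from $b=1/m$ and $k=0$. As long as $b\le1-1/m$, repeat the following step:
\begin{itemize}
\item if $\mu_b$ is $k$-narrow, replace $b$ by $b+\eta_k$;
\item otherwise, replace $k$ by $k+1$.
\end{itemize}
Let $k_*\le d$ be the final value of $k$. For $k\le k_*$ let $a_k$ be the value of $b$ when the index $k$ is first reached, and let $a_{k_*+1}$ be the final value of $b$. These numbers lie in $\mathcal G$, and
\[
1/m=a_0\le a_1\le\dots\le a_{k_*+1},\qquad 1-1/m<a_{k_*+1}\le1 .
\]
By construction:
\begin{itemize}
\item[(i)] $a_{k+1}-a_k$ is a multiple of $\eta_k$, and $\mu_b$ is $k$-narrow for every $b\in[a_k,a_{k+1})\cap(a_k+\eta_k\Z)$;
\item[(ii)] for $1\le k\le k_*$, the measure $\mu_{a_k}$ is not $(k-1)$-narrow.
\end{itemize}

For fixed $(b,k)$, the probability that $\mu_b$ is $k$-narrow but $u$ is not within $\delta^{b+\eta_k}$ of $\Sigma_{b,k}$ is at most $\kappa$. With probability at least $\frac12$, this happens for no pair $(b,k)$. The number of possible sequences $(a_k)$ is bounded in terms of $m$ and $n$. We can therefore find an event $\mathcal E_0$, of probability at least $c(m,n)>0$, on which no such failure occurs and the sequence $(a_k)$ is constant. From now on $k_*$ and $a_k$ denote these constant values.

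For $1\le j\le k\le k_*$, draw $\xi^{k,j}$ from the conditional law of $\xi$ given $([\xi]_{a_k},p)$. We use the original probability measure here, and make the draws independent given $(\xi,t)$. Each pair $(\xi^{k,j},t)$ has the same law as $(\xi,t)$. Given $(\xi,t)$, the velocity $u^{k,j}$ has law $\mu_{a_k}$.

The affine span of $u,u^{k,1},\dots,u^{k,j-1}$ lies in a $(k-1)$-plane. On $\mathcal E_0$, property (ii) shows that $u^{k,j}$ is at distance at least $\delta^{a_k+\eta_{k-1}}$ from this span with probability at least $\kappa$, whatever the earlier draws. Let $\mathcal E\subset\mathcal E_0$ be the event that this holds for all $j$ and $k$. Its probability is at least $\kappa^{d^2}c(m,n)$, a bound independent of $\delta$.

\emph{All entropies below are computed conditionally on $\mathcal E$.} After this conditioning, $(\xi,t)$ and all pairs $(\xi^{k,j},t)$ are spread when $N$ is large. Put
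\[
\Delta_k=a_{k+1}-a_k,\qquad F_k=H([\xi]_{a_{k+1}}\mid[\xi]_{a_k},p),\qquad G_k=H([x]_{a_{k+1}}\mid[\xi]_{a_k},t).
\]
We have $\eta_k\le1/m\le a_k$, and $\eta_{k-1}=\eta_k/m^3$ for $k\ge1$. So if $\Delta_k>0$, Proposition \ref{prop block} applies with $(a,a',\eta)=(a_k,a_{k+1},\eta_k)$. Adding $kF_k$ to both sides of its conclusion gives
\begin{equation}\label{eq blocks}
dF_k\le k(F_k+G_k-d\Delta_k)+k(d-k)\Delta_k+O(1/m)+o(1).
\end{equation}
If $\Delta_k=0$, then $F_k=0$ and \eqref{eq blocks} is trivial.

\subsection{Summation over the blocks}

For $0\le k\le k_*$, condition \eqref{eq ball} gives
\[
d(1-a_k)+o(1)\ge H(\xi\mid[\xi]_{a_k},t)=H([x]_1\mid[\xi]_{a_k},t)+H(\xi\mid[\xi]_{a_k},p).
\]
By the chain rule, the last term is at least $\sum_{i=k}^{k_*}F_i$. Since $([\xi]_{a_i},t)$ essentially determines $[x]_{a_i}$, we also have
\[
H([x]_1\mid[\xi]_{a_k},t)\ge\sum_{i=k}^{k_*}H([x]_{a_{i+1}}\mid[x]_{a_i},[\xi]_{a_i},t)\ge\sum_{i=k}^{k_*}G_i-o(1).
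\]
As $1-a_k\le\sum_{i\ge k}\Delta_i+1/m$, it follows that
\[
\sum_{i=k}^{k_*}(F_i+G_i-d\Delta_i)\le d/m+o(1).
\]
Adding these inequalities for $k=1,\dots,k_*$ yields
\[
\sum_{i=0}^{k_*}i\,(F_i+G_i-d\Delta_i)\le O(1/m)+o(1).
\]
We now sum \eqref{eq blocks} over $k$ and use $\sum_k\Delta_k\le1$. The result is
\[
\sum_{k=0}^{k_*}F_k\le\max_k\frac{k(d-k)}d+O(1/m)+o(1)=n-s_n+O(1/m)+o(1).
\]

The scales outside the blocks contribute little: $H([\xi]_{a_0})\le2d/m+o(1)$, and $H(\xi\mid[\xi]_{a_{k_*+1}})\le d/m+o(1)$ by \eqref{eq ball}. Hence $H(\xi\mid p)\le n-s_n+O(1/m)+o(1)$. By \eqref{eq spread},
\[
H(p)=H(\xi,t)-H(\xi\mid p)\ge s_n-O(1/m)-o(1).
\]
Choose $m$ large in terms of $\epsilon$, and then $\delta$ small. Then $p$ takes at least $\delta^{-s_n+\epsilon}$ values. This proves Proposition \ref{prop discrete}, and with it Theorems \ref{thm family} and \ref{thm finite}.\qed

\section{Genericity and proof of Theorem \ref{thm generic}}\label{sec generic}

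\begin{lemma}\label{lem perturb}
There are an integer $l=l(n)$ and a symmetric polynomial matrix $B(t)=O(t^3)$ with the following property. Let $D(t)$ be any smooth symmetric $d\times d$ matrix function. For all but finitely many $s\in\R$, the function $\det(P+(D(t)+sB(t))Q)$ vanishes to order at most $l$ at $0$ for every admissible pair $(P,Q)$.
\end{lemma}

\begin{proof}
Let $B_{ij}=B_{ji}=t^{N_{ij}}$, where the $N_{ij}$, $i\le j$, are distinct elements of $\{n,n^2,\dots\}$. Let $\mathfrak m$ run over the monomials of degree at most $d$ in the entries of a symmetric matrix, including $1$. Then $\mathfrak m(B(t))=t^{e(\mathfrak m)}$, and the exponents $e(\mathfrak m)$ are distinct by uniqueness of expansions in base $n$. Let $l$ be the largest of them.

Form the square matrix whose $(\mathfrak m,\mathfrak m')$ entry is the Taylor coefficient of $t^{e(\mathfrak m')}$ in $\mathfrak m(D(t)+sB(t))$. Its row $\mathfrak m$ is a polynomial in $s$ of degree $\deg\mathfrak m$, whose leading coefficient is the unit vector indexed by $\mathfrak m$. Its determinant is thus a monic polynomial in $s$. If $s$ is not a root, then every nonzero polynomial of degree at most $d$ on symmetric matrices vanishes to order at most $l$ along $D(t)+sB(t)$. By Lemma \ref{lem polynomial}, $S\mapsto\det(P+SQ)$ is such a polynomial.
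\end{proof}

In view of Theorem \ref{thm finite}, the following proposition completes the proof of Theorem \ref{thm generic}.

\begin{prop}
The set $\mathbf T$ is open and dense in $\mathbf H$.
\end{prop}

\begin{proof}
Multiplying $P$ and $Q$ on the right by the same invertible matrix does not change the order of vanishing. It thus suffices to test the compact set of pairs for which $\binom PQ$ has orthonormal columns. Where $\nabla_x\nabla_y\phi(0;0)$ is invertible, the $l$-jet of $D$ at $0$ depends continuously on a finite jet of $\phi$ at the origin. So transversality order at most $l$ is an open condition for each $l$, and $\mathbf T$ is open.

For density, let $\phi\in\mathbf H$, and let $\chi(\mathbf x;y)$ be a compactly supported cutoff equal to $1$ near the origin. Adding a small multiple of a compactly supported smooth function preserves $(H_1)$ and $(H_2)$. After adding a small multiple of $\chi\langle x,y\rangle$, we may assume that $\nabla_x\nabla_y\phi(0;0)$ is invertible. Now set
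\[
\phi_s=\phi+\tfrac s2\,\chi\,\langle y,B(t)y\rangle .
\]
The added term has zero $y$-gradient at $y=0$, so the curve $X_0$ is unchanged. Near $t=0$ the matrix \eqref{eq D} becomes $D+sB$. By Lemma \ref{lem perturb}, $\phi_s\in\mathbf T$ for all small $s\ne0$.
\end{proof}

\section{An application to Nikodym sets on Riemannian manifolds}\label{sec Nikodym}

Guo, Liu and Xi \cite[Section 8]{GLX} obtained the bound $\frac{15}7$ for local Nikodym sets of generic metrics in dimension three, and expected analogues in higher dimensions. We prove such a result for all $n\ge3$, with the geodesics localized in both position and direction.

Let $\mathcal M$ be a smooth $n$-manifold, and fix a chart $(x,t)$ centered at a point. Given a metric $g$ and a small $\xi\in\R^{2d}$, let $x=\gamma(\xi,t)$ be the unparametrized geodesic with $(\gamma(\xi,0),\partial_t\gamma(\xi,0))=\xi$. We call $E$ a \emph{local Nikodym set} for $(g,\varepsilon_g)$ if every point of some measurable set of positive volume lies on a segment
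\[
\{(\gamma(\xi,t),t):|t|\le\varepsilon_g\},\qquad|\xi|\le\varepsilon_g,
\]
that meets $E$ in a set of positive length.

\begin{theorem}\label{thm manifold}
For a set of metrics $g$ on $\mathcal M$ that is open and dense in the $C^\infty$ topology, there is $\varepsilon_g>0$ such that every local Nikodym set for $(g,\varepsilon_g)$ has Hausdorff dimension at least $s_n$.
\end{theorem}

\begin{proof}
Condition $(T_1)$ is automatic. Suppose that $(T_2)$ holds and that $\varepsilon_g$ is small. By Fubini's theorem, the set of positive volume in the definition has a slice $\{t=t_0\}$ of positive $d$-dimensional measure. Theorem \ref{thm family} with $\Theta(\xi)=\gamma(\xi,t_0)$ then gives the bound. Condition $(T_2)$ is open in $g$, by the compactness argument of Section \ref{sec generic}. It remains to prove that it is dense.

Modulo the tangent to the central geodesic, the fields $(\nabla_\xi\gamma(0,t)\zeta,0)$, $\zeta\in\R^{2d}$, are exactly the normal Jacobi fields. Changes of frame and of parameter preserve orders of vanishing. So $(T_2)$ says that the determinant of any $d$ linearly independent normal Jacobi fields vanishes to bounded order at $0$.

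We may therefore use Fermi coordinates for $g$ along this geodesic, again denoted $(x,t)$. In them $g_{tt}=1-\langle R(t)x,x\rangle+O(|x|^3)$ with $R$ symmetric, and the Jacobi equation is $z''+Rz=0$. Suppose that $Y$ is an invertible matrix solution and that $Y^TY'$ is symmetric. Direct differentiation shows that the general solution is
\begin{equation}\label{eq Jacobi}
z(t)=Y(t)(\alpha+D(t)\beta),\qquad D(t)=\int_0^t(Y^TY)^{-1},\qquad\alpha,\beta\in\R^d .
\end{equation}
This applies to the solution with $Y(0)=\Id$ and $Y'(0)=0$, which we now fix.

With $B$ from Lemma \ref{lem perturb}, put $C_s=(D'+sB')^{-1}$. For small $s$ and $t$, solve
\[
Y_s^TY_s'=\tfrac12C_s',\qquad Y_s(0)=\Id .
\]
Then $Y_0=Y$ and $Y_s^TY_s=C_s$. The matrix $Y_s^TY_s''=\frac12C_s''-(Y_s')^TY_s'$ is symmetric, and hence so is $R_s=-Y_s''Y_s^{-1}$. Let
\[
g_s=g-\chi\,\langle(R_s-R)(t)x,x\rangle\,dt^2,
\]
where $\chi$ is a fixed cutoff of small support, equal to $1$ near the origin. Then $g_s\to g$ smoothly as $s\to0$.

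The two metrics agree to first order along the $t$-axis, so the axis is still a geodesic with the same parallel frame. Its Jacobi equation near $0$ is $z''+R_sz=0$. Formula \eqref{eq Jacobi} now holds with $Y_s$ and $D+sB$ in place of $Y$ and $D$. By Lemma \ref{lem perturb}, $g_s$ satisfies $(T_2)$ for all small $s\ne0$.
\end{proof}

\end{document}
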